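\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ent}{ent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Phase Transitions for Powers of Schur--Weyl Measures]
{Phase Transitions for Powers of Plancherel and Schur--Weyl Measures}
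\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weighting Young diagrams by the $\beta$-th power of the dimension of the corresponding representation of the symmetric group gives a family of measures which joins the typical dimension ($\beta=2$) to the maximal one ($\beta=\infty$). We prove that this family, its Schur--Weyl analog and the one-dimensional lattice log-gas undergo infinitely many phase transitions. Where the density of descending steps of the boundary is a reduced fraction $p/q$, the boundary is rough for $\beta<2q^2$ and crystalline for $\beta\geq Cq^2$. At an irrational density it is rough for all $\beta$. The value $2q^2$ is the exact threshold within the class of measures obtained by reweighting finitely many hook lengths.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Y^n_N$ be the set of Young diagrams with $n$ cells and at most $N$ rows. A diagram $\lambda\in\Y^n_N$ labels an irreducible representation of the symmetric group, of dimension $\dim\lambda$, and an isotypic component $E_\lambda$ of $(\mathbb{C}^N)^{\otimes n}$. In terms of the hook lengths $h_\square$ and the contents $c_\square$ of the cells of $\lambda$, the Schur--Weyl measure is
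\begin{equation}\label{eq:SW}
\PP^n_N(\lambda)=\frac{\dim E_\lambda}{N^n}=n!\prod_{\square\in\lambda}\frac{1+c_\square/N}{h_\square^2}.
\end{equation}
We allow $N=\infty$, in which case the product gives the Plancherel measure $(\dim\lambda)^2/n!$. Throughout, either $N=\infty$ and $c=0$, or $\sqrt n/N\to c\in(0,\infty)$.

Given $\beta>0$ and a finitely supported function $g:\{1,2,\dots\}\to\mathbb{R}$, consider the probability measure
\begin{equation*}
\MM^n_N(\lambda)=\frac1Z\,\PP^n_N(\lambda)^{\beta/2}\prod_{\square\in\lambda}e^{g(h_\square)}.
\end{equation*}
The main case is $g=0$. Then $\beta=2$ selects a typical component, $\beta\to\infty$ selects a component of maximal dimension, and $Z$ determines the R\'enyi entropy of $\PP^n_N$ of order $\beta/2$. We are interested in how the first regime turns into the second.

Encode the boundary of $\lambda$ by the sequence $\eta(\lambda)\in\{0,1\}^\Z$, where $\eta_k=1$ if $k=\lambda_i-i$ for some $i\geq1$. The limit shape depends neither on $\beta$ nor on $g$. For $|x-c|<2$ it gives the ones near the position $x\sqrt n$ the density
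\begin{equation*}
\rho_c(x)=\frac1\pi\arccos\frac{c+x}{2\sqrt{1+cx}}\in(0,1).
\end{equation*}
To see the effect of $\beta$ one has to look at the scale of single cells. Sample $\lambda$ from $\MM^n_N$, choose $k$ uniformly among the integers with $|k/\sqrt n-x|\leq\eps$, and take the law of $(\eta_{k+j})_{j\in\Z}$. A \emph{local limit at $x$} is any weak limit point of these laws as first $n\to\infty$ and then $\eps\to0$. Local limits exist by compactness, and they are stationary.

For a stationary law $P$ on $\{0,1\}^\Z$ and $\rho\in(0,1)$, put
\begin{equation*}
V_P(r)=\E_P(\eta_1+\dots+\eta_r-\rho r)^2 .
\end{equation*}
Up to a factor $4$, this is the mean square deviation of the boundary from a straight line over a distance $r$. We call $P$ \emph{rough} if
\begin{equation*}
\liminf_{R\to\infty}\frac1{R\ln R}\sum_{r\leq R}V_P(r)>0
\end{equation*}
and almost every ergodic component of $P$ is weakly mixing. The second condition excludes periodic and quasiperiodic order of every kind. We call $P$ \emph{crystalline} if
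\begin{equation*}
\sup_rV_P(r)<\infty\qquad\text{and}\qquad
\liminf_{R\to\infty}\E_P\Big|\frac1R\sum_{j=1}^R\eta_je^{2\pi\ii\rho j}\Big|^2>0 .
\end{equation*}

Our main result is the following theorem.

\begin{theorem}\label{thm:main}
Let $|x-c|<2$ and let $P$ be a local limit at $x$. Let $q$ be the denominator of $\rho=\rho_c(x)$ in lowest terms, with $q=\infty$ if $\rho$ is irrational.
\begin{enumerate}
\item[(i)] If $\beta<2q^2$, then $P$ is rough, for every $g$.
\item[(ii)] There is an absolute constant $C_0$ such that $P$ is crystalline if $g=0$ and $\beta\geq C_0q^2$.
\item[(iii)] If $\beta>2q^2$ and $g(h)=t(q-h)_+^2$, where $t$ is large enough in terms of $\beta/q^2$, then $P$ is crystalline.
\end{enumerate}
\end{theorem}

Thus for $g=0$ every rational slope has a phase transition of its own, located at $\beta\asymp q^2$, and no irrational slope has one. Parts (i) and (iii) show that $2q^2$ is the exact threshold for the class of measures $\MM^n_N$. For example, the center of the Plancherel limit shape has $\rho=\frac12$. Under the weights $(\dim\lambda)^\beta z^{\#\{\text{corners of }\lambda\}}$ it is rough for every $z>0$ if $\beta<8$, and crystalline for large $z$ if $\beta>8$.

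{\it Note}: We do not prove that the transition occurs exactly at $2q^2$ when $g=0$. For that case we obtain $2q^2$ as a lower bound, together with the order of magnitude. We also say nothing about $\beta=2q^2$ itself, or about the length, as a function of $n$, of the crystalline part of the boundary.

\subsection{Typical and maximal dimensions}
Vershik and Kerov \cite{VK} showed that the typical and the maximal value of $\dim\lambda$ both have the form $\sqrt{n!}\,e^{-\Theta(\sqrt n)}$. Bufetov \cite{Bu} proved that for the typical value the constant in the exponent converges, and Mkrtchyan \cite{M1,M2} obtained the Schur--Weyl analogs of these results. The proofs of convergence rely on the fact that at $\beta=2$ the boundary is locally a discrete sine process \cite{BOO,M2}, which is rough at every density. For the maximal value the convergence was proven recently by Aggarwal and Elboim \cite{AE}.

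The measures proportional to $(\dim\lambda)^\beta$ were proposed by Vershik \cite{V}. Their limit shape is that of the Plancherel measure; see \cite{HX}. They are not determinantal for $\beta\neq2$, and no loop equations are known for them. It is pointed out in \cite{AE} that the crystallization theory of continuous log-gases had not been developed for these discrete ones. To our knowledge, no phase transition had been proven for them.

\subsection{The lattice log-gas}
The local model behind Theorem \ref{thm:main} is a gas on $\Z$ with logarithmic repulsion. Its periodic version, studied by Gaudin \cite{Ga}, gives a set of $N$ distinct $M$-th roots of unity the weight
\begin{equation}\label{eq:circle}
\prod_{i<j}|z_i-z_j|^\beta .
\end{equation}
Here no averaging over positions is needed.

\begin{theorem}\label{thm:circle}
Let $M\to\infty$ and $N/M\to\rho\in(0,1)$, and let $q$ be the denominator of $\rho$. Every weak limit point of the law of the occupation variables under \eqref{eq:circle} is rough if $\beta<2q^2$, and crystalline if $\beta\geq C_0q^2$.
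\end{theorem}

Renormalization group arguments of Narayan and Shastry \cite{NS} and of St\'ephan, Misguich and Pasquier \cite{SMP} predict a transition at $\beta=8$ for $\rho=\frac12$, and the same heuristic gives $2q^2$ in general. Theorem \ref{thm:circle} establishes the transition, and roughness in the entire predicted range below the threshold. The continuous log-gas behaves differently: at every $\beta$ its free energy has a unique minimizer \cite{EHL}, the $\mathrm{Sine}_\beta$ process, which is tail trivial \cite{AS}.

The closest rigorous results concern chains with $1/r^2$ interaction. For the Ising chain, order at low temperature is due to Fr\"ohlich and Spencer \cite{FS}, and the analog of the threshold $2q^2$ to Aizenman, Chayes, Chayes and Newman \cite{ACCN} and Imbrie and Newman \cite{IN}. For the untilted discrete Gaussian chain see \cite{KH,FZ,Gar}. These works do not treat the hard core or the dependence on the density which are present here.

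\subsection{Outline of the paper}
Section \ref{sec:background} recalls the variational formula for $\PP^n_N$ and defines a free energy for stationary sequences. In Section \ref{sec:local} we show that local limits minimize it. This is a lattice version of ideas of Lebl\'e and Serfaty \cite{LS}; see also \cite{CL}. The rest of the paper concerns arbitrary minimizers, and uses neither uniqueness nor correlation inequalities.

In Section \ref{sec:rough} we insert short words into a sample at random places, a distance of order $\ell$ apart. An insertion which shifts the height by $1/q$ costs energy $\frac{\beta}{2q^2}\ln\ell$. It gains entropy $\ln\ell$ if its position can be read off from the result, which would be possible in a sample that is not rough. This is a rigorous form of the argument of Thouless \cite{Th}; compare \cite{SS}.

In Section \ref{sec:proof} we erase isolated neutral groups of defects scale by scale, and deduce the main theorems from an estimate on the defects that remain. That estimate is proven in Section \ref{sec:contour}. The multiscale counting there follows the idea of \cite{FS}, and the form of the energy which singles out the ground states goes back to Hubbard \cite{Hu}.

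\section{Background}
\label{sec:background}

\subsection{The variational formula}
Let $\mathcal{L}_\lambda$ be the boundary of the rotated diagram. It equals $|t|$ for large $|t|$ and has slope $1-2\eta_k$ on $[k,k+1]$. Let $\Omega_c$ be Biane's limit shape \cite{Bi}, which for $c=0$ is the Vershik--Kerov--Logan--Shepp curve. It is $1$-Lipschitz, and $\Omega_c'=1-2\rho_c$ on $(c-2,c+2)$. With $c_n=\sqrt n/N$, put
\begin{equation*}
F_\lambda(t)=\mathcal{L}_\lambda(t)-\sqrt n\,\Omega_{c_n}\Big(\frac t{\sqrt n}\Big),\qquad
\|F\|^2=\iint\Big(\frac{F(s)-F(t)}{s-t}\Big)^2ds\,dt .
\end{equation*}

\begin{proposition}[\cite{VK} for $N=\infty$; Propositions 2.1 and 3.1 of \cite{M1}]\label{prop:var}
There is a constant $C$ such that $\ln\PP^n_N(\lambda)\leq-\frac18\|F_\lambda\|^2+C\sqrt n$ for all $\lambda\in\Y^n_N$.
\end{proposition}

{\it Note}: The cited results are identities, reproduced in \cite{AE} and \cite{M2}. Besides $\frac18\|F_\lambda\|^2$, the expression for $-\ln\PP^n_N(\lambda)$ contains a nonnegative sum over hooks, a nonnegative integral outside the bulk, and terms which are $O(\ln n)$. We need only the inequality.

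\begin{corollary}\label{cor:apriori}
We have $\E_{\MM^n_N}\|F_\lambda\|^2\leq C\sqrt n$, with $C$ independent of $n$.
\end{corollary}
\begin{proof}
The number of cells with hook length $r$ is
\begin{equation}\label{eq:hooks}
\sum_j\eta_j(1-\eta_{j-r}).
\end{equation}
It is at most $r$ times the number of corners, hence at most $r\sqrt{2n}$. So $\sum_\square g(h_\square)=O(\sqrt n)$. There are at most $e^{C\sqrt n}$ diagrams, so $\max\PP^n_N\geq e^{-C\sqrt n}$ and $Z\geq e^{-C\sqrt n}$. Therefore $\MM^n_N(\lambda)\leq\exp(C\sqrt n-\frac\beta{16}\|F_\lambda\|^2)$. Summing over the diagrams with $\|F_\lambda\|^2$ above a given level gives the claim.
\end{proof}

\subsection{Free energy}
Fix $\rho\in(0,1)$. The \emph{height function} of $\eta\in\{0,1\}^\Z$ is the sequence $S$ with $S_j-S_{j-1}=\eta_j-\rho$. Unless we say otherwise, $S_0=0$. Put $J(1)=0$ and, for $r\geq2$,
\begin{equation*}
J(r)=\frac\beta2\ln\frac{r^2}{r^2-1}+\frac{g(r+1)-2g(r)+g(r-1)}2 .
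\end{equation*}
Thus $2J$ is the second difference of $g-\beta\ln$. Fix $r_0$ such that the term with $g$ vanishes for $r>r_0$. In that range $J$ is decreasing, and $0\leq J(r)-\beta/(2r^2)=O(r^{-4})$.

We write $\HH$ for Shannon entropy and $\ent$ for entropy per site. The energy and the free energy of a stationary law $P$ are
\begin{equation*}
\cE_\rho(P)=\sum_{r\geq2}J(r)V_P(r),\qquad \cF_\rho(P)=\cE_\rho(P)-\ent(P).
\end{equation*}
A minimizer of $\cF_\rho$ is called an \emph{equilibrium state} at density $\rho$. We will also apply $\cE_\rho$ and $\ent$ to concatenations of stationary sequences of blocks. These are made stationary by choosing the origin at random, and their energy and entropy per site are those per block divided by the mean length of a block.

\begin{lemma}\label{lem:basic}
{\rm(a)} Almost every ergodic component of an equilibrium state is an equilibrium state. Every equilibrium state satisfies $\sum_rV_P(r)/r^2\leq C(\beta,g)$.

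{\rm(b)} If $\cE_\rho(P)<\infty$, then $\E_P\eta_0=\rho$, and $V_P^*(L)=\max_{r\leq L}V_P(r)$ satisfies $\sum_k2^{-k}V_P^*(2^k)<\infty$. In particular $V_P(r)=o(r)$.
\end{lemma}
\begin{proof}
Energy and entropy are both integrals over the ergodic decomposition. For $U$ uniform in $[0,1]$, the stationary sequence $\lceil j\rho+U\rceil-\lceil(j-1)\rho+U\rceil$ has $|S_r|<1$, so $\min\cF_\rho\leq\sum|J(r)|$. Since $\ent\leq\ln2$, this gives (a).

For (b), use $V_P(r)\geq r^2(\E_P\eta_0-\rho)^2$. Also average the inequality $V_P(r)\leq2V_P(s)+2V_P(r+s)$ over $L<s\leq2L$, which gives $V_P^*(L)/L\leq C\sum_{L<s\leq3L}V_P(s)/s^2$.
\end{proof}

\section{Local limits are equilibrium states}
\label{sec:local}

\subsection{The Gibbs property}
Let $I\subset\Z$ be a finite interval. Call $\eta$ and $\eta'$ \emph{$I$-equivalent} if they agree outside $I$ and have the same values of $\sum_{j\in I}\eta_j$ and of $\sum_{j\in I}j\eta_j$. Choose their height functions to agree to the left of $I$. Then $\delta=S'-S$ is supported in $I$ and $\sum_j\delta_j=0$. Put
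\begin{align*}
A_r&=\sum_j\big[(S'_{j+r}-S'_j)^2-(S_{j+r}-S_j)^2\big]\\
&=\sum_j(\delta_{j+r}-\delta_j)^2+2\sum_j\delta_j(2S_j-S_{j+r}-S_{j-r}).
\end{align*}
This does not depend on $\rho$. Since $S$ is Lipschitz and $\sum\delta_j=0$, it is bounded by a constant which depends only on $|I|$. Hence the series
\begin{equation*}
D(\eta,\eta')=\sum_rJ(r)A_r
\end{equation*}
converges uniformly, and $D$ is continuous in the configuration outside $I$.

We call $P$ a \emph{Gibbs measure} if for every $I$, conditionally on the $I$-equivalence class, the probabilities of $\eta'$ and $\eta$ have ratio $e^{-D(\eta,\eta')}$. By the continuity of $D$, this property passes to weak limits.

\begin{lemma}\label{lem:ratio}
Let $I$ be an interval of fixed length with $I/\sqrt n$ in a fixed compact subset of $(c-2,c+2)$, and let $n$ be large. If $\lambda\in\Y^n_N$ and $\eta'$ is $I$-equivalent to $\eta=\eta(\lambda)$, then $\eta'=\eta(\lambda')$ for some $\lambda'\in\Y^n_N$, and
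\begin{equation*}
\MM^n_N(\lambda')/\MM^n_N(\lambda)=\exp\big(-D(\eta,\eta')+O(1/N)\big).
\end{equation*}
\end{lemma}
\begin{proof}
The two conserved sums ensure that $\eta'$ encodes a diagram with $n$ cells. For finite $N$ we have $N+k\asymp N$ on $I$, because $1+cx>0$ in the bulk. So the bound on the number of rows is preserved. The number of cells of content $k$ changes by a bounded amount, only for $k$ within distance $1$ of $I$, and these changes sum to zero. Hence the product over contents in \eqref{eq:SW} changes by a factor $1+O(1/N)$.

Let $\psi=g-\beta\ln$ and $\pi_r=\sum_j(\eta'_j\eta'_{j-r}-\eta_j\eta_{j-r})$. By \eqref{eq:hooks}, the number of hooks of length $r$ decreases by $\pi_r$. Therefore $\pi_r=0$ for large $r$, $\sum_r\pi_r=0$, and $\sum_\square\psi(h_\square)$ decreases by $\sum_r\pi_r\psi(r)$. Expanding the squares gives $A_s=2\sum_r(s-r)_+\pi_r$. For $1\leq r\leq R$ we have
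\begin{equation*}
\psi(r)=a_R+b_Rr+2\sum_{s=2}^RJ(s)(s-r)_+,\qquad b_R=\psi(R+1)-\psi(R).
\end{equation*}
Since $b_R\to0$, letting $R\to\infty$ gives $\sum_r\pi_r\psi(r)=D(\eta,\eta')$.
\end{proof}

\subsection{Gibbs measures minimize the free energy}

\begin{lemma}\label{lem:gibbs}
A stationary Gibbs measure $P$ with $\cE_\rho(P)<\infty$ is an equilibrium state at density $\rho$.
\end{lemma}
\begin{proof}
Let $Q$ be stationary with $\cE_\rho(Q)<\infty$. Put $V=V_P+V_Q$ and $V^*=V_P^*+V_Q^*$. By Lemma \ref{lem:basic}(b), $V^*(L)=o(L/\ln L)$ along a subsequence of the powers of $2$. Along it choose integers $m$ such that
\begin{equation*}
V^*(L)+\ln^2L=o(m^2),\qquad m^2=o(L/\ln L).
\end{equation*}
Let $I=[1,L]$ and $M=L/16$, and let $\eta\sim P$ and $\xi\sim Q$ be independent.

We first modify $\xi$ so that it can replace $\eta$ on $I$. Let $\Lambda\subset I$ consist of the two buffers $[1,m]$ and $[M+1,M+m]$, and of the disjoint pairs $\{2M+2\cdot2^k,\,2M+3\cdot2^k\}$ with $1\leq2^k\leq M$. Suppose $\zeta$ equals $\eta$ outside $I$ and $\xi$ on $I\setminus\Lambda$. It is $I$-equivalent to $\eta$ exactly when $\sum_\Lambda\zeta_j=a$ and $\sum_\Lambda j\zeta_j=b$, for certain $a,b$ depending on $\eta$ and $\xi$. Summation by parts and the choice of $m$ give, in probability,
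\begin{equation*}
a=2\rho m+o(m),\qquad b=\rho mM+o(mM).
\end{equation*}
Put a one at the left site of each pair, $l$ ones at the left end of the second buffer, and the remaining ones at the left end of the first buffer. This is possible for all $l$ with $|l/m-\rho|\leq\frac12\min(\rho,1-\rho)$. The sum $\sum_\Lambda j\zeta_j$ is $lM+o(mM)$, and it increases with $l$ in steps of at most $M+m$. So for some $l$ it falls short of $b$ by an integer in $[0,2M)$. We make up the difference by moving ones inside the pairs, following its binary expansion. This defines $\zeta$ on an event $G$ of probability $1-o(1)$. Off $G$ put $\zeta=\eta$.

Let $\mathcal{C}$ be the common $I$-equivalence class of $\eta$ and $\zeta$. On a finite set the Gibbs distribution minimizes energy minus entropy, so
\begin{equation*}
\E D(\eta,\zeta)\geq\HH(\zeta\,|\,\mathcal{C})-\HH(\eta\,|\,\mathcal{C}).
\end{equation*}
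The last entropy is at most $L\ent(P)+o(L)$. Given $\eta$, on $G$ the sequence $\zeta$ determines all but $o(L)$ letters of $\xi|_I$. Hence $\HH(\zeta\,|\,\mathcal{C})\geq L\ent(Q)-o(L)$. It remains to show that
\begin{equation}\label{eq:Dbound}
\E D(\eta,\zeta)\leq L\cE_\rho(Q)-L\cE_\rho(P)+o(L).
\end{equation}

Write $D(\eta,\zeta)=E(S^\zeta)-E(S^\eta)$, where $E(S)$ is the sum of $J(j-i)(S_j-S_i)^2$ over the pairs $i<j$ with a point in $[1,L-1]$. Keep only the pairs inside $[0,L]$ at distance at most $r_1$, and let $r_1\to\infty$ after $L\to\infty$. This gives $\E[1_GE(S^\eta)]\geq L\cE_\rho(P)-o(L)$.

In $E(S^\zeta)$, the pairs at distance at most $r_0$ contribute the same as for $\xi$, up to $o(L)$. The other pairs define a nonnegative quadratic form $E^+$. Let $\tilde S$ equal $S^\xi$ on $[1,L-1]$ and $S^\eta$ elsewhere. The pairs inside $[1,L-1]$ contribute at most $L\sum_{r>r_0}J(r)V_Q(r)$ to $\E E^+(\tilde S)$. Splitting the increments at $0$ or at $L$, we bound the contribution of the other pairs by
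\begin{equation*}
C\sum_{r\geq1}V(r)\min\Big(\frac1r,\frac L{r^2}\Big)+CV^*(L)\ln L=o(L).
\end{equation*}
On $G$, the function $S^\zeta-\tilde S$ is supported in $I$ and has total variation $O(m)$. It is therefore a sum of $O(m)$ signed indicators of subintervals of $I$, each with $E^+=O(\ln L)$. Hence $E^+(S^\zeta-\tilde S)=O(m^2\ln L)=o(L)$. The triangle inequality for $\sqrt{E^+}$ now gives $\E[1_GE(S^\zeta)]\leq L\cE_\rho(Q)+o(L)$, and \eqref{eq:Dbound} follows.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{prop:limit}
Every local limit at $x$ is an equilibrium state at density $\rho_c(x)$. Every limit point in Theorem \ref{thm:circle} is an equilibrium state at density $\rho$, with $g=0$.
\end{proposition}
\begin{proof}
Fix a small $\eps$. Along a further subsequence, the joint law of $k/\sqrt n$ and $(\eta_{k+j})_j$ converges to $\frac{dy}{2\eps}P_y$ on $[x-\eps,x+\eps]\times\{0,1\}^\Z$. For almost every $y$ the law $P_y$ is stationary, and by Lemma \ref{lem:ratio} it is Gibbs. For fixed $r$,
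\begin{equation*}
F_\lambda(k+r)-F_\lambda(k)=-2\sum_{j=k}^{k+r-1}\big(\eta_j-\rho_c(k/\sqrt n)\big)+o(1).
\end{equation*}
Since $F_\lambda$ is $2$-Lipschitz, the sum of $r^{-2}(F_\lambda(k+r)-F_\lambda(k))^2$ over $r\geq2$ and over the $O(\sqrt n)$ values of $k$ is at most $C\|F_\lambda\|^2+C\sqrt n$. Corollary \ref{cor:apriori} therefore gives $\cE_{\rho_c(y)}(P_y)<\infty$ for almost every $y$. By Lemma \ref{lem:gibbs}, $P_y$ is an equilibrium state, so the bound in Lemma \ref{lem:basic}(a) holds for it, uniformly in $y$ and $\eps$.

Now let $\eps\to0$. The averages of the $P_y$ are stationary and Gibbs, hence so is the local limit. By Fatou's lemma it has finite energy at density $\rho_c(x)$. Lemma \ref{lem:gibbs} applies once more.

For \eqref{eq:circle}, take height functions with respect to the density $N/M$, so that they are periodic. Let $2J_M(r)$ be the second difference of $-\beta\ln\sin(\pi r/M)$ for $2\leq r\leq M/2$, with $J_M(M/2)$ halved. Then $J_M(r)\asymp r^{-2}$ uniformly in $M$, and $J_M(r)\to J(r)$. Expanding the squares, as in Lemma \ref{lem:ratio}, shows that the weight \eqref{eq:circle} is proportional to
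\begin{equation*}
\exp\Big(-\sum_{2\leq r\leq M/2}J_M(r)\sum_{j\bmod M}(S_{j+r}-S_j)^2\Big).
\end{equation*}
So every limit point is Gibbs. There are at most $2^M$ configurations, and one of them has $|S_j-S_i|<1$ for all $i,j$. Hence the sum in the exponent has mean $O(M)$, and every limit point has finite energy.
\end{proof}

\section{The rough phase}
\label{sec:rough}

\begin{proposition}\label{prop:rough}
Let $q\leq\infty$ be the denominator of $\rho$. If $\beta<2q^2$, then every equilibrium state at density $\rho$ is rough.
\end{proposition}

\subsection{Inserting words}
The \emph{charge} of a finite binary word $u$ is $e(u)=\sum_j(u_j-\rho)$. Call $u$ \emph{light} if $0<\frac\beta2e(u)^2<1$. If $\beta<2q^2$, there are light words with charge of either sign. Moreover, for each sign their lengths do not all lie in a proper subgroup of $\Z$. Indeed, for $\rho=p/q$ there are words of charge $\pm1/q$ of every length $m$ with $pm\equiv\mp1\pmod q$. For irrational $\rho$, the numbers $m\rho$ with $m\equiv1\pmod d$ are dense modulo $1$ for every $d$.

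Fix light words $u_\pm$ with charges $e_-<0<e_+$, and put $\kappa=\frac\beta2\max(e_+^2,e_-^2)<1$. Let $P$ be an equilibrium state, let $\eta\sim P$, and let $T$ be independent of $\eta$ and uniform on $\{0,\dots,\ell-1\}$. Let $Y_\pm$ be the word obtained from $\eta_1\dots\eta_{3\ell}$ by inserting $u_\pm$ after $\eta_{\ell+T}$. Constants in this section do not depend on $\ell$.

\begin{lemma}\label{lem:insert}
We have $\max_\pm\HH(T\,|\,Y_\pm)\geq(1-\kappa)\ln\ell-C$.
\end{lemma}
\begin{proof}
Let $(\chi_t)_{t\in\Z}$ be an orbit of the rotation of $[e_-,e_+)$ which adds $e_+$ to negative points and $e_-$ to the others, with $\chi_0$ uniform and independent of $\eta$. Cut $\eta$ into blocks of length $3\ell$. In block $t$ insert the word of charge $\chi_{t+1}-\chi_t$ as above, using an independent copy $T_t$ of $T$. We estimate the free energy of the resulting sequence.

Given $\chi$, the pair $(\eta,(T_t))$ carries the same information as the new sequence together with $(T_t)$. So the entropy of the new sequence per block is at least
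\begin{equation}\label{eq:entgain}
3\ell\ent(P)+\ln\ell-\max_\pm\HH(T\,|\,Y_\pm).
\end{equation}

At an old point $i$ the new height is $S_i+\chi(i)$, where $\chi(i)$ is the current value of the orbit. Consider pairs of old points $i<j$. Those with $j-i\leq r_0$ contribute as before, up to $O(1)$ per block. For the others the distance does not decrease, so the coupling is at most $J(j-i)$. Since $\E(S_j-S_i)=0$, conditionally on the insertions the mean square increment is
\begin{equation*}
V_P(j-i)+(\chi(j)-\chi(i))^2 .
\end{equation*}
The function $\chi(i)$ is bounded, and its jumps are more than $\ell$ apart. So the second term contributes, per block, at most
\begin{equation*}
\max(e_+^2,e_-^2)\sum_{r_0<r\leq\ell}rJ(r)+C\ell\sum_{r>\ell}|J(r)|\leq\kappa\ln\ell+C .
\end{equation*}
Finally, each block has $O(1)$ new points. The pairs containing one of them contribute at most $C\sum_r(V_P(r)+1)/r^2\leq C$. The energy per block is thus at most
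\begin{equation}\label{eq:encost}
3\ell\,\cE_\rho(P)+\kappa\ln\ell+C .
\end{equation}
The new blocks have mean length $3\ell+O(1)$. Since $P$ minimizes $\cF_\rho$, the difference of \eqref{eq:encost} and \eqref{eq:entgain} is at least $3\ell\cF_\rho(P)-C$. This is the claim.
\end{proof}

\subsection{Locating an insertion}
Fix an integer $b$ with $\ln6\leq\frac{1-\kappa}2\ln b$. Let $\ell=b^K$,  and let $d_k$, $0\leq k<K$, be the digits of $T$ in base $b$. Suppose that $\hat d_k$ is a function of $Y_\pm$ and of the digits above $d_k$. Let $\alpha_k$ be the larger, over the two signs, of the probabilities that $\hat d_k-d_k\notin\{0,1,2\}$. By Fano's inequality, the entropy of $d_k$ given $Y_\pm$ and the higher digits is at most $\ln6+\alpha_k\ln b$. The chain rule and Lemma \ref{lem:insert} give
\begin{equation}\label{eq:errors}
\sum_{k<K}\alpha_k\geq\frac{1-\kappa}2K-C .
\end{equation}
So every method of locating the insertion must fail on a positive fraction of the scales.

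We use estimators of the following kind. Put $s=b^k$ and $T'=\sum_{j>k}d_jb^j$, and let
\begin{equation*}
I_i=\ell+T'+is+\{1,\dots,s\},\qquad -1\leq i<b .
\end{equation*}
Once $s$ exceeds the lengths of $u_\pm$, the interval $I_i$ precedes the inserted word for $i<d_k$, and follows it for $i\geq d_k+2$. Given a statistic $B_i$ computed from $Y_\pm$ on $I_i$ and a threshold $\theta>0$, let $\hat d_k$ be the least $i\geq0$ with $|B_i-B_{-1}|>\theta$. If there is none, put $\hat d_k=b$.

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Let the inserted word have length $m$ and charge $e$. Take for $B_i$ the mean height of $Y_\pm$ on $I_i$, and $\theta=|e|/2$. Let $\bar S_i$ be the mean of $S$ on $I_i$. For $i<d_k$ we have $B_i=\bar S_i$. For $i\geq d_k+2$, $B_i$ is $e$ plus the mean of $S$ on $I_i-m$. It then differs from $e+\bar S_i$ by at most $m\sqrt{V_P(s)}/s\leq Cs^{-1/2}$ in $L^2$. By Chebyshev's inequality,
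\begin{equation*}
\alpha_k\leq C(v_k+b^{-k}),\qquad v_k=\E(\bar S_1-\bar S_0)^2 .
\end{equation*}
Let $\sin^2(\pi y)\,\sigma(dy)$ be the spectral measure of $\eta-\rho$ on $[-\frac12,\frac12]$. It has no atom at $0$, since $V_P(r)=o(r)$. Then
\begin{equation*}
V_P(r)=\int\sin^2(\pi ry)\,\sigma(dy),\qquad
v_k=\int\frac{\sin^4(\pi sy)}{s^2\sin^2(\pi y)}\,\sigma(dy).
\end{equation*}
The last integrand is at most $C\min(|sy|,|sy|^{-1})^2$. Summing over $s=b^k$ and using \eqref{eq:errors}, we obtain
\begin{equation*}
\frac{1-\kappa}2K-C\leq C\sum_{k<K}v_k\leq C\int\min(1,|\ell y|)^2\,\sigma(dy)\leq\frac C\ell\sum_{r\leq\ell}V_P(r).
\end{equation*}
This proves the first condition of roughness along powers of $b$, and hence along all integers.

For the second condition we may assume, by Lemma \ref{lem:basic}(a), that $P$ is ergodic. Suppose that the shift has an eigenvalue $e^{2\pi\ii y}\neq1$. Choose $u_\pm$ so that neither length lies in the proper subgroup $\{m:my\in\Z\}$. Some function $f$ of finitely many coordinates has a nonzero projection $f_y$ on the eigenspace, and $|f_y|$ is constant. Let $f_j$ denote $f$ evaluated on the sequence shifted by $j$. By the mean ergodic theorem, the average of $e^{-2\pi\ii yj}f_j(\eta)$ over an interval tends to $f_y$ in $L^2$ as the length grows, uniformly in the position of the interval.

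Take for $B_i$ the average of $e^{-2\pi\ii yj}f_j(Y_\pm)$ over $I_i$, omitting the $O(1)$ terms which depend on letters outside $I_i$. As $k\to\infty$, it is close in $L^2$ to $f_y$ for $i<d_k$, and to $e^{-2\pi\ii ym}f_y$ for $i\geq d_k+2$. With $\theta=\frac12|1-e^{2\pi\ii ym}|\,|f_y|$ we get $\alpha_k\to0$, uniformly in $K$. This contradicts \eqref{eq:errors}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

It remains to treat the crystalline phase. In this section and the next, $\rho=p/q$ in lowest terms, and $g$ is convex and vanishes for $h\geq q$. Put
\begin{equation*}
\beta'=\frac\beta{2q^2},\qquad J_0=\min_{2\leq r\leq q}J(r).
\end{equation*}
Then $J_0\geq\beta'$, and we can take $r_0=q$. Let $\omega_j=\lceil j\rho\rceil-\lceil(j-1)\rho\rceil$. This sequence has period $q$.

\begin{proposition}\label{prop:crystal}
For every $\eps\in(0,\frac1{100}]$ there is $J_*$, depending only on $\eps$, with the following property. If $\beta'\geq1+20\eps$ and $J_0\geq J_*$, then every equilibrium state at density $p/q$ is crystalline.
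\end{proposition}

\subsection{Defects}
Divide $\Z$ into blocks $\{mq,\dots,mq+q-1\}$, $m\in\Z$, and let $\bS_m$ be the vector of the heights on block $m$. Heights are now considered up to an additive integer, and all constructions below commute with the shift by $q$.

Since $qS_j\equiv-pj\pmod q$, the numbers $qS_j$ in a block form a complete system of residues modulo $q$. Call the block \emph{flat} if they are $q$ consecutive integers in some order, that is, if the heights in it differ by less than $1$. The periodic continuation of a flat block has the form $\lceil j\rho+a/q\rceil-j\rho$ with $a\in\Z$, so it is the height function of a translate of $\omega$. Define the \emph{weight} of block $m$ by
\begin{equation}\label{eq:weight}
w_m=\sum_{i<j}\big\lfloor|S_j-S_i|\big\rfloor+\sum_i|S_{i+q}-S_i|,
\end{equation}
where $i$ and $j$ run over the block. This is an integer, and it vanishes exactly when the block is flat and $\bS_{m+1}=\bS_m$. If $w_m>0$, we call $m$ a \emph{defect}.

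\subsection{Erasing neutral clusters}
Let $L_1$ be a large constant depending only on $\eps$, and put
\begin{equation*}
L_{k+1}=L_k^{1+\eps},\qquad R_k=L_{k+1}/2,\qquad W_k=L_k^{\eps/2}.
\end{equation*}
Distances between blocks are measured in blocks. Suppose that $a\leq b$ are defects, that $b-a\leq4L_k$, and that no defect outside $[a,b]$ is within distance $R_k$ of $[a,b]$. We call the set of defects in $[a,b]$ a \emph{$k$-cluster} with \emph{span} $[a,b]$. Its weight is the sum of the weights of its defects. Distinct $k$-clusters are more than $R_k$ apart.

For such a cluster the blocks $a$ and $b+1$ are flat. The cluster is \emph{neutral} if $\bS_a=\bS_{b+1}$, and \emph{charged} otherwise. To \emph{erase} a neutral cluster is to replace $\bS_m$ by $\bS_a$ for all $m\in[a,b]$. The result is again a height function. The defects of the cluster disappear and all other weights are unchanged.

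Let $S^{(1)}=S$ be sampled from an equilibrium state. Obtain $S^{(k+1)}$ from $S^{(k)}$ by erasing all neutral $k$-clusters of weight at most $W_k$. Let $\cU_k$ be the set of defects of $S^{(k)}$. The difference $\delta^{(k)}=S^{(k)}-S^{(k+1)}$ is integer valued and is supported on the spans of the erased clusters. By \eqref{eq:weight},
\begin{equation}\label{eq:deltak}
\sum_{j\in\text{block }m}|\delta^{(k)}_j|\leq W_k\qquad\text{for all }m .
\end{equation}

\begin{lemma}[The contour estimate]\label{lem:contour}
Assume the hypotheses of Proposition \ref{prop:crystal}, with $L_1$ and then $J_*$ large enough in terms of $\eps$. For every $K\geq1$, the probability that block $0$ is within distance $4L_K$ of $\cU_K$ is at most $13\,e^{-J_0/3}L_K^{-13\eps}$.
\end{lemma}

We postpone the proof to Section \ref{sec:contour}.

\begin{proof}[Proof of Proposition \ref{prop:crystal}]
By \eqref{eq:deltak} and Lemma \ref{lem:contour}, the $L^2$ norm of $\sum_{j=0}^{q-1}|\delta_j^{(k)}|$ is at most $4e^{-J_0/6}L_k^{-6\eps}$. So $S^{(k)}$ converges almost surely at each site. The limit $S^\infty$ has no defects, hence it is the height function of a random translate of $\omega$. If $J_*$ is large, $\delta=S-S^\infty$ satisfies
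\begin{equation*}
\Big\|\sum_{j=0}^{q-1}|\delta_j|\Big\|_{L^2}\leq\frac14 .
\end{equation*}
As $|S^\infty_r-S^\infty_0|<1$, this gives $V_P(r)\leq\frac94$ for all $r$. Further,
\begin{equation*}
\Big|\frac1q\sum_{j=1}^q\omega_je^{2\pi\ii\rho j}\Big|=\frac{\sin(\pi p/q)}{q\sin(\pi/q)}\geq\frac1q,
\end{equation*}
and $\eta_j$ differs from the translate of $\omega$ by $\delta_j-\delta_{j-1}$. Hence the $L^2$ norm of $\frac1R\sum_{j=1}^R\eta_je^{2\pi\ii\rho j}$ is at least $\frac1{2q}-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:circle}]
By Proposition \ref{prop:limit}, the laws in question are equilibrium states. The statements about roughness follow from Proposition \ref{prop:rough}. For $g=0$ apply Proposition \ref{prop:crystal} with $\eps=\frac1{100}$. Since $J_0\geq\beta'$, we can take $C_0=2\max(2,J_*)$. For $g(h)=t(q-h)_+^2$ we have $J_0\geq t/2$. In this case choose $\eps\leq\frac1{100}$ with $\beta'\geq1+20\eps$, and then $t\geq2J_*$.
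\end{proof}

\section{The contour estimate}
\label{sec:contour}

In this section we prove Lemma \ref{lem:contour}. Fix $K$. We will compare $\eta$ with the sequence obtained by removing the defects in $\cU_K$ and keeping the clusters erased before step $K$. Here $C$ denotes absolute constants, and $C_\eps$ denotes constants depending on $\eps$ and $L_1$. Densities of sets of blocks are taken per block.

Write $\bar S=S^{(K)}$, $\cU=\cU_K$ and $\delta=S-\bar S=\sum_{k<K}\delta^{(k)}$, and let $\bar\eta$ be the sequence with height function $\bar S$. Since $\delta$ is bounded, $\bar\eta$ has finite energy. Let $\bar w$ be the mean weight of a block of $\bar S$.

Put $\varphi(t)=\lfloor t\rfloor\lceil t\rceil$. This function is nonnegative, vanishes for $|t|<1$, is at least $\lfloor|t|\rfloor$, and equals $t^2$ at integers. On each coset of $\Z$ the function $t^2-\varphi(t)$ is affine. The increments over distance $r$ of $\bar S$, and of the height function of $\omega$, lie in the coset $\Z-\rho r$ and have mean zero. Hence the excess energy per block is
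\begin{equation}\label{eq:excess}
\cX:=q\cE_\rho(\bar\eta)-q\cE_\rho(\omega)=\E\sum_{i=0}^{q-1}\sum_{r\geq2}J(r)\,\varphi(\bar S_{i+r}-\bar S_i).
\end{equation}
By \eqref{eq:weight}, the terms with $r\leq q$ contribute at least $J_0\bar w$.

\subsection{Removing the remaining defects}

\begin{lemma}\label{lem:surgery}
If $L_1$ is large, then $(1-\eps)\cX\leq q\ent(\bar\eta)$.
\end{lemma}
\begin{proof}
Call a maximal interval of blocks not in $\cU$ a \emph{run}. On each run $\bar\eta_j=\omega_{j+\tau}$, where $\tau\in\{0,\dots,q-1\}$ depends on the run. The function $\delta$ vanishes within distance $R_1$ of $\cU$. On each run, move $\delta$ to the right by $\tau$ sites, and call the result $\delta'$. Adding $\delta'$ to the height function of $\omega$ gives the height function of a binary sequence $\eta'$. Away from $\cU$ we have $\eta_j=\eta'_{j+\tau}$, and near $\cU$ we have $\eta_j=\bar\eta_j$. So $\eta$ is a function of $(\eta',\bar\eta)$. Since $\eta$ minimizes the free energy,
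\begin{equation}\label{eq:compare}
\cE_\rho(\eta)-\cE_\rho(\eta')\leq\ent(\eta)-\ent(\eta')\leq\ent(\bar\eta).
\end{equation}

For $i$ in a run, let $\tilde S^i$ be the periodic continuation of $\bar S$ from that run. Let $\tau(i)$ be the shift of the run. Expanding both quadratic energies and using stationarity, we obtain
\begin{equation*}
q\cE_\rho(\eta)-q\cE_\rho(\eta')=\cX+2X_1-X_2,
\end{equation*}
where
\begin{align*}
X_1&=\E\sum_{i=0}^{q-1}\delta_i\sum_{j\neq i}J(|i-j|)\,(\tilde S^i_j-\bar S_j),\\
X_2&=\E\sum_{i=0}^{q-1}\sum_{j\neq i}\delta_i\delta_j\big[J(|i-j|)-J(|i+\tau(i)-j-\tau(j)|)\big].
\end{align*}
Put $\vartheta=\sum_kL_kW_k/R_k=2\sum_kL_k^{-\eps/2}$. This tends to $0$ as $L_1\to\infty$.

To bound $X_1$, consider a cluster $\gamma$ erased at step $k<K$. It contributes at most $5L_kW_k$ to $\sum_i|\delta_i^{(k)}|$. Let $Z_\gamma$ be the set of blocks within distance $R_k/3$ of its span. For fixed $k$ these sets are disjoint. No point of $\cU$ is within distance $R_k$ of the span.

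Let $i$ be a site in the span, and suppose $\tilde S^i_j\neq\bar S_j$. Then the block of $j$ is more than $R_k$ away from the span. Each block of $Z_\gamma$ contains a site $i'\equiv j\pmod q$. For this site $\bar S_{i'}=\tilde S^i_j$, so that $|\tilde S^i_j-\bar S_j|\leq\varphi(\bar S_j-\bar S_{i'})$. Also $J(|i-j|)\leq CJ(|i'-j|)$. Averaging over the blocks of $Z_\gamma$ gives
\begin{equation*}
\sum_jJ(|i-j|)\,|\tilde S^i_j-\bar S_j|\leq\frac C{R_k}\sum_{i'\text{ in }Z_\gamma}\ \sum_{j\neq i'}J(|i'-j|)\,\varphi(\bar S_j-\bar S_{i'}).
\end{equation*}
Summing over $i$, $\gamma$ and $k$ and using \eqref{eq:excess}, we get $|X_1|\leq C\vartheta\cX$.

Only pairs of sites in different runs contribute to $X_2$. If they lie in blocks $m$ and $m'$, the bracket is at most $C\beta'|m-m'|^{-3}$ in absolute value. Let $z\in\cU$. At most $CR/R_k$ clusters erased at step $k$ come within distance $R$ of $z$, and none does if $R\leq R_k$. So the sum of $|\delta_i|$ over the blocks within distance $R$ of $z$ is at most $C\vartheta R$. Summing over dyadic values $R$ of $|m-m'|$, we find that the pairs separated by $z$ contribute at most $C\beta'\vartheta^2\sum_RR^{-1}\leq C\beta'\vartheta^2$. The density of $\cU$ is at most $\bar w$, so $|X_2|\leq C\vartheta^2\beta'\bar w\leq C\vartheta^2\cX$. The lemma now follows from \eqref{eq:compare}.
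\end{proof}

\subsection{Entropy of the remaining defects}
Choose sets $\cU=\cN_0\supset\cN_1\supset\dots\supset\cN_K$, where $\cN_k$ is a maximal subset of $\cN_{k-1}$ whose points are more than $L_k$ apart. This can be done in a jointly stationary way, by selecting points greedily in the order given by independent uniform labels. Every point of $\cU$ is within distance $L_1+\dots+L_k\leq2L_k$ of $\cN_k$. Let $\nu_k$ be the density of $\cN_k$, so that $\nu_k\leq\nu_0\leq\bar w$. Put
\begin{equation*}
t_k=\ln L_k,\qquad\Delta_k=t_{k+1}-t_k=\eps t_k,\qquad\Sigma=\sum_{k=1}^{K-1}\nu_k\Delta_k .
\end{equation*}
Summation by parts gives
\begin{equation}\label{eq:abel}
\sum_{k=0}^{K-1}(\nu_k-\nu_{k+1})t_{k+1}=\nu_0t_1+\Sigma-\nu_Kt_K .
\end{equation}
We may assume $\nu_K>0$, since otherwise $\cU$ is empty.

\begin{lemma}\label{lem:entropy}
If $L_1$ is large, then
\begin{equation*}
q\ent(\bar\eta)\leq(1+\eps)\Sigma+C_\eps\bar w+\nu_K\ln\frac1{\nu_KL_K}.
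\end{equation*}
\end{lemma}
\begin{proof}
A stationary set of density $a$ contained in a known set of density at most $A$ has conditional entropy at most $a\ln(eA/a)$ per block. The set $\cN_k\setminus\cN_{k+1}$ lies in the $L_{k+1}$-neighborhood of $\cN_{k+1}$, which has density at most $3L_{k+1}\nu_{k+1}$. Since $a\ln(eA/a)\leq A$ for all $a,A>0$, the entropy of $\cN_k$ given $\cN_{k+1}$ is at most $(\nu_k-\nu_{k+1})t_{k+1}+3\nu_{k+1}$. The entropy of $\cN_K$ is at most $\nu_K\ln(e/\nu_K)$. Add these bounds and use \eqref{eq:abel} and $3\leq\eps\Delta_1$. This bounds the entropy of $\cU$ per block by an expression of the stated form.

It remains to describe $\bar\eta$, given $\cU$, with $O(w)$ bits for each defect of weight $w$. The vector $\bar\bS_m$ is determined by the sum of its entries and by its \emph{shape}, which is the set $\{q\bar S_j\}$ up to translation. The sum changes by an integer of modulus at most $w_m$ from block $m$ to block $m+1$.

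A complete system of residues modulo $q$ has exactly one translate with sum $q(q+1)/2$. Listed in increasing order, this translate is the window of a minimal coset representative of the affine symmetric group modulo the finite one. By Shi's formula \cite[Proposition 8.3.1]{BB}, its Coxeter length is the first sum in \eqref{eq:weight}. By Bott's formula \cite[Theorem 7.1.10]{BB}, the generating function of these representatives by length is $\prod_{i=1}^{q-1}(1-z^i)^{-1}$. So at most $2^E$ shapes have length $E$.

Thus $w_m$, the shape and the change of the sum can be encoded with $O(w_m)$ bits at each defect. Nothing is needed at the other blocks. This adds at most $C\bar w$ to the entropy.
\end{proof}

\subsection{Energy of the remaining defects}

\begin{lemma}\label{lem:energy}
If $L_1$ is large, then
\begin{equation*}
\cX\geq J_0\bar w+(1+20\eps)(1-\eps)\big((1-3\eps)\Sigma-C_\eps\bar w\big).
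\end{equation*}
\end{lemma}
\begin{proof}
For $1\leq k<K$, let $\mu_k$ be the density of charged $k$-clusters of $\bar S$. Take one, with span $[a,b]$, and let $5L_k<m\leq R_k$. There are at least $m-4L_k$ blocks $z$ with $z\leq a$ and $z+m>b$. For each of them $\bar\bS_z=\bar\bS_a\neq\bar\bS_{b+1}=\bar\bS_{z+m}$. So some pair of sites at distance $mq$ in these two blocks contributes at least $J(mq)\geq\beta'/m^2$ to \eqref{eq:excess}. The cluster therefore contributes at least
\begin{equation*}
\beta'\sum_{5L_k<m\leq R_k}\frac{m-4L_k}{m^2}\geq\beta'(\Delta_k-C)\geq(1+20\eps)(1-\eps)\Delta_k .
\end{equation*}
No pair is used twice, for different clusters or for different $k$. Hence
\begin{equation}\label{eq:charged}
\cX\geq J_0\bar w+(1+20\eps)(1-\eps)\sum_{k=1}^{K-1}\mu_k\Delta_k .
\end{equation}

We now bound $\mu_k$ from below. Call $z\in\cN_k$ \emph{lonely} if no other point of $\cN_k$ is within distance $L_{k+1}$ of it. A point of $\cN_{k+1}$ which is not lonely in $\cN_k$ is within this distance of a point of $\cN_k\setminus\cN_{k+1}$, and each of the latter serves at most two points of $\cN_{k+1}$. So the points of $\cN_k$ which are not lonely have density at most $3(\nu_k-\nu_{k+1})$.

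If $z$ is lonely, then $\gamma=\cU\cap[z-2L_k,z+2L_k]$ is at distance more than $L_{k+1}-4L_k\geq R_k$ from the rest of $\cU$. So it is a $k$-cluster of $\bar S$. No defect within distance $R_k$ of $\gamma$ was erased at a step $k'\geq k$, because its $k'$-cluster would have contained a point of $\gamma$. Hence $\gamma$ is also a $k$-cluster of $S^{(k)}$, with the same heights on and next to its span. It was not erased at step $k$, so it is charged or has weight more than $W_k$. Clusters of the second kind have density at most $\bar w/W_k$. Thus
\begin{equation*}
\mu_k\geq\nu_k-3(\nu_k-\nu_{k+1})-\bar w/W_k .
\end{equation*}
By \eqref{eq:abel} and $\Delta_k\leq\eps t_{k+1}$, we have $\sum_k(\nu_k-\nu_{k+1})\Delta_k\leq\eps(\nu_0t_1+\Sigma)$. Also $\sum_k\Delta_k/W_k\leq C_\eps$. Therefore $\sum_k\mu_k\Delta_k\geq(1-3\eps)\Sigma-C_\eps\bar w$, and \eqref{eq:charged} gives the lemma.
\end{proof}

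\begin{proof}[Proof of Lemma \ref{lem:contour}]
For $\eps\leq\frac1{100}$ we have $(1+20\eps)(1-\eps)^2(1-3\eps)\geq1+14\eps$. Combining Lemmas \ref{lem:surgery}, \ref{lem:entropy} and \ref{lem:energy}, we obtain
\begin{equation*}
\Big(\frac{J_0}2-C_\eps\Big)\bar w+13\eps\Sigma\leq\nu_K\ln\frac1{\nu_KL_K}.
\end{equation*}
Now $\bar w\geq\nu_K$ and $\Sigma\geq\nu_K(t_K-t_1)$. If $J_*$ is large enough in terms of $\eps$ and $L_1$, it follows that
\begin{equation*}
\nu_KL_K\leq e^{-J_0/3}L_K^{-13\eps}.
\end{equation*}
A block within distance $4L_K$ of $\cU$ is within distance $6L_K$ of $\cN_K$. For block $0$ this has probability at most $13\,\nu_KL_K$.
\end{proof}

\end{document}
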